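\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage[margin=28mm]{geometry}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{gmm}{(GMM)}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cO}{\mathcal O}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}
\title[Finite generation of upper cluster algebras]
{Finite generation of upper cluster algebras and of functions on log Calabi--Yau varieties}
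\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
Upper cluster algebras need not be finitely generated. We prove that an
upper cluster algebra over $\C$ is finitely generated if and only if the
exponents of its elements, in one cluster, span a polyhedral cone. We give
a similar criterion for the ring of regular functions on any log
Calabi--Yau variety. Both criteria rest on the existence of good minimal
models, proved in a recent preprint of OpenAI. Without that input, we show
that a reddening sequence implies finite generation and Gorenstein
canonical singularities, for arbitrary geometric coefficients. The same
conclusion holds for every connected quiver of finite mutation type
without coefficients.
\end{abstract}

\subjclass[2020]{Primary 13F60; Secondary 14E30, 14J32}
\keywords{Upper cluster algebras, finite generation, log Calabi--Yau
varieties, log canonical rings}

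\maketitle

\section{Introduction}

We work over $\C$. Our first three results use the following statement,
which is proved in the preprint \cite[Theorem~11.1]{OA}. See
\cite[Theorems~1.1 and~1.3]{HL} for a K\"ahler version. We abbreviate
simple normal crossings to snc, and follow \cite{KM} for klt, dlt and lc
pairs.

\begin{gmm}
A projective $\Q$-factorial dlt pair $(X,B)$ with rational boundary has a
good minimal model whenever $K_X+B$ is pseudoeffective.
\end{gmm}

Since the examples of D.~Speyer \cite{Spe} and of M.~Gross, P.~Hacking and
S.~Keel \cite{GHK}, it has been a problem to determine which upper cluster
algebras are finitely generated. We give a necessary and sufficient
condition, in a setting that does not depend on the shape of the exchange
relations.

Let $K=\C(x_1,\dots,x_m)$ and
$\Omega_x=d\log x_1\wedge\dots\wedge d\log x_m$. A \emph{chart} is a
subring
$$
 \C[y_1^{\pm1},\dots,y_l^{\pm1},y_{l+1},\dots,y_m]\subset K,
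 \qquad 0\le l\le m,
$$
where $y_1,\dots,y_m$ generate $K$ and $\Omega_y$ is a constant multiple
of $\Omega_x$. Let $\cU$ be the intersection of any family of charts, one
of which has $y=x$. Upper cluster algebras are of this form, whether or
not the frozen variables are inverted. The \emph{Newton cone}
$C(\cU)\subset\R^m$ is the convex cone generated by the exponents of all
monomials in $x$ that occur in elements of $\cU$. We do not take its
closure.

\begin{theorem}\label{main}
Assume \textup{(GMM)}. Then $\cU$ is a finitely generated $\C$-algebra if
and only if the cone $C(\cU)$ is generated by finitely many vectors.
\end{theorem}

Nothing similar holds for arbitrary subalgebras. After a general linear
change of coordinates, every subalgebra of $\C[x_1,\dots,x_m]$ other than
$\C$ has the positive orthant as its Newton cone. The proof of
Theorem~\ref{main} also gives a statement valid for every $\cU$, finitely
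generated or not.

\begin{corollary}\label{rees}
Assume \textup{(GMM)}. Let $P$ be the Newton polytope of a nonzero element
of $\cU$, and let $\cU_k$ be the space of elements of $\cU$ whose
exponents lie in $kP$. Then $\bigoplus_{k\ge0}\cU_k$ is finitely
generated. In particular, $\dim\cU_k$ is a quasi-polynomial for $k\gg0$.
\end{corollary}

A \emph{log Calabi--Yau variety} is a smooth variety $U$ with a nowhere
vanishing top form $\Omega$ that has at most simple poles on an snc
compactification. An \emph{lc place} is a prime divisor on a normal
birational model of $U$ along which $\Omega$ has a simple pole.

\begin{theorem}\label{logcy}
Assume \textup{(GMM)}, and let $U$ be a log Calabi--Yau variety. Then
$\cO(U)$ is finitely generated if and only if there are
$f_1,\dots,f_k\in\cO(U)$ such that every lc place which is a pole of some
element of $\cO(U)$ is a pole of some $f_i$.
\end{theorem}

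The next two results are independent of (GMM).

\begin{theorem}\label{red}
Let $\cU$ be the upper cluster algebra of a skew-symmetrizable seed of
geometric type, with any subset of the frozen variables inverted. Suppose
that the seed has a reddening sequence or, more generally, that the
$g$-vectors of the cluster variables do not lie in a closed half-space
through the origin. Then $\cU$ is finitely generated, and $\Spec\cU$ has
Gorenstein canonical singularities.
\end{theorem}

\begin{corollary}\label{finite}
The coefficient-free upper cluster algebra of a connected quiver of finite
mutation type is finitely generated and has Gorenstein canonical
singularities. This includes the quivers of closed punctured surfaces and
the quiver $X_7$.
\end{corollary}

Each of these rings is cut out by divisors of log discrepancy zero or one
with respect to a volume form. Finitely many functions define an affine
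variety, and we pass to a log smooth model over it. By Dickson's lemma, we
can choose the model so that the ring consists of the functions with poles
on a single divisor $S$. The form vanishes only on $S$, so the ring is a
quotient of a log canonical ring (Proposition~\ref{key}). In
Theorem~\ref{red} no lc place has a centre on the affine variety, and
\cite{BCHM} suffices. Some hypothesis is needed there even without
coefficients (Example~\ref{square}).

\medskip\noindent\textbf{Related work.}
Upper cluster algebras were introduced by A.~Berenstein, S.~Fomin and
A.~Zelevinsky, who proved finite generation for coprime acyclic seeds
\cite{BFZ}. G.~Muller extended this to the locally acyclic case
\cite{Mul}, where the singularities are canonical by \cite{BMRS}.
J.~Matherne and G.~Muller computed several other examples \cite{MM}. The
description of cluster varieties as log Calabi--Yau varieties glued from
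tori is from \cite{GHK}. The study of finite generation through functions
with poles on a divisor goes back to O.~Zariski \cite{Zar}.

The closest result to Theorem~\ref{red} is due to Gross, Hacking, Keel and
M.~Kontsevich \cite{GHKK}. Under the same hypothesis on $g$-vectors they
obtain a theta basis and finite generation for principal coefficients.
Their results pass to very general specializations, and to seeds
satisfying a convexity condition such as full rank. Theorem~\ref{red}
needs no such condition, and to our knowledge it is new without one. We do
not decide whether theta functions span $\cU$ in this generality.

\section{Preliminaries}

\noindent\textbf{Divisors and volume forms.}
Let $K$ be a function field. A \emph{divisor of $K$} is a valuation
$v=\ord_E$, where $E$ is a prime divisor on a normal model of $K$. For a
nonzero rational top form $\Omega$ we put
$$
 A_\Omega(v)=1+\ord_E(\Omega)\in\Z ,
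$$
and we call $v$ an lc place of $\Omega$ if $A_\Omega(v)=0$. If $v$ has a
centre on a normal model $Y$, then $A_\Omega(v)$ is the log discrepancy
$a(v,Y,-\dv_Y\Omega)$.

Let $\Gamma$ be a reduced snc divisor on a smooth model $Y$, and let $v$
have a centre on $Y$. Then $a(v,Y,\Gamma)\ge0$. If equality holds, the
centre is a stratum of $\Gamma$, and $v$ is monomial in the local
equations of $\Gamma$ at the generic point of that stratum
\cite[\S\S3.1 and~5.1]{JM}. We apply this to the toric boundary of
$(\mathbb P^1)^m$. The lc places of $\Omega_x$ are then exactly the
valuations
\begin{equation}\label{toric}
 v_w\Big(\sum_u c_ux^u\Big)=\min\{\langle w,u\rangle\mid c_u\ne0\},
 \qquad w\in\Z^m\text{ primitive}.
\end{equation}

\medskip\noindent\textbf{Log canonical rings.}
We use the minimal model program (MMP) only through the next lemma. Its
proof is a standard reduction to the projective case.

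\begin{lemma}\label{lcring}
Let $Y\to W$ be a projective morphism from a smooth variety to an affine
variety. Let $\Delta$ be a boundary $\Q$-divisor on $Y$ with snc support
such that $K_Y+\Delta\sim_\Q E\ge0$. Suppose that \textup{(GMM)} holds, or
that $Y\to W$ is birational and $\lfloor\Delta\rfloor=0$. Then
$\cO(Y\setminus\Supp E)$ is finitely generated.
\end{lemma}
\begin{proof}
Take $r>0$ with $rE$ integral. The ring in question is the union of the
spaces $H^0(Y,krE)$, so it is a quotient of
$\bigoplus_{k\ge0}H^0(Y,krE)$. It is enough to show that this graded ring
is finitely generated for some $r$. In the birational klt case this is
\cite[Theorem~1.2]{BCHM}, applied over the normalization of $W$.

Assume (GMM). Let $\overline W$ be the projective closure of $W$ in an
affine embedding. Extend $Y\to W$ to a morphism
$\overline Y\to\overline W$ from a smooth projective variety, so that $Y$
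is the preimage of $W$ and the closure $\overline\Delta$ has snc support.
Let $H$ be the pullback of the hyperplane at infinity. It is base point
free, with support $\overline Y\setminus Y$. Hence there is an integer
$N>2\dim Y$ for which $K_{\overline Y}+\overline\Delta+NH$ is
$\Q$-linearly equivalent to an effective divisor.

Choose $H'\sim_\Q NH$ with $(\overline Y,\overline\Delta+H')$ dlt, and run
an MMP for this pair with ample scaling. It ends with a good minimal model
by (GMM) and \cite[Theorem~4.1]{Bir}; see also \cite[Theorem~1.3]{HL}.
Suppose that the steps up to a given model are over $\overline W$. On that
model $H$ is nef and Cartier, so the next extremal ray is
$(K+\overline\Delta)$-negative. It is spanned by a curve $C$ with
$-(K+\overline\Delta)\cdot C\le2\dim Y$ \cite[Theorem~1.1]{Fuj}. Since
$N>2\dim Y$, we get $H\cdot C=0$. Thus the whole MMP is over
$\overline W$.

As $H'|_Y\sim_\Q0$, over $W$ we obtain a model of $(Y,\Delta)$ on which
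the log canonical divisor is semiample. This model is projective over $W$
and has the same sections in sufficiently divisible degrees. Finite
generation follows.
\end{proof}

\noindent\textbf{Cluster algebras.}
A seed of geometric type consists of mutable variables $x_1,\dots,x_n$,
frozen variables $x_{n+1},\dots,x_m$, and an integer $m\times n$ matrix
$(b_{ij})$ whose upper $n\times n$ block is skew-symmetrizable. Mutation
at $k\le n$ changes the matrix as in \cite{BFZ} and replaces $x_k$ by
$x_k'$, where
$$
 x_kx_k'=\prod_{b_{ik}>0}x_i^{b_{ik}}+\prod_{b_{ik}<0}x_i^{-b_{ik}} .
$$
The right side does not involve $x_k$, so mutation changes $\Omega_x$ only
by a sign. Fix a set $J$ of frozen indices. Each seed in the mutation
class defines a chart, in which we invert all variables except the $x_j$
with $j\in J$. The upper cluster algebra $\cU$ is the intersection of
these charts. It contains every cluster variable
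\cite[Proposition~11.2]{FZ2}.

By \cite[Corollary~6.3]{FZ4}, a cluster variable with $g$-vector
$g\in\Z^n$ equals
$$
 x_1^{g_1}\cdots x_n^{g_n}\,F(\hat y_1,\dots,\hat y_n),
 \qquad \hat y_j=\prod_{i=1}^m x_i^{b_{ij}},
$$
times a Laurent monomial in the frozen variables. The polynomial $F$ has
constant term one and nonnegative coefficients \cite{GHKK}, so no
cancellation occurs. If $\pi\colon\R^m\to\R^n$ is the projection to the
mutable coordinates, we conclude that
\begin{equation}\label{gvectors}
 \pi(C(\cU))\ \text{contains the $g$-vector of every cluster variable}.
\end{equation}
A reddening sequence, for instance a maximal green sequence, ends at a
cluster whose $g$-vectors are $-e_1,\dots,-e_n$ in some order; see
\cite{BDP,NZ}. The initial cluster has $g$-vectors $e_1,\dots,e_n$.

\begin{example}\label{square}
Take the quiver
$1\rightrightarrows2\rightrightarrows3\rightrightarrows4\rightrightarrows1$
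without frozen variables. Mutating at both $1$ and $3$, or at both $2$ and
$4$, reverses all arrows. Put $s=x_3/x_1$, $t=x_4/x_2$, $z_1=x_1$ and
$z_2=x_2$. Alternating the two operations gives the charts
$\C[s^{\pm1},t^{\pm1},z_k^{\pm1},z_{k+1}^{\pm1}]$, where
$$
 z_jz_{j+2}=\frac{1+t^2}{s}\,z_{j+1}^2\quad(j\text{ odd}),\qquad
 z_jz_{j+2}=\frac{1+s^2}{t}\,z_{j+1}^2\quad(j\text{ even}).
$$
Let $v_k$ be the order along $s=\sqrt{-1}$ in the $k$-th chart. The
sequence $j\mapsto v_k(z_j)$ vanishes at $k$ and $k+1$, and its second
differences are alternately $0$ and $1$. Hence $v_k(x_1)\to\infty$. Each
chart is a localization of $\cU$, so $x_1$ lies in infinitely many primes
of height one. Thus $\cU$ is not Noetherian.
\end{example}

\section{Rings defined by divisors of log discrepancy at most one}

Let $K$ be a function field, $\Omega$ a nonzero rational top form, and
$R_0\subset K$ a finitely generated subalgebra. A divisor of $K$ is
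\emph{over $R_0$} if it is nonnegative on $R_0$. Such a divisor has a
centre on every model of $K$ that is proper over $\Spec R_0$.

\begin{proposition}\label{key}
Suppose that $A_\Omega\ge0$ on all divisors over $R_0$. Let $\cV$ be a set
of divisors over $R_0$ with $A_\Omega=1$, which contains all but finitely
many prime divisors on some normal model of $K$. Put
$$
 R=\{f\in K\mid v(f)\ge0\text{ for all }v\in\cV
 \text{ and all lc places }v\text{ over }R_0\}.
$$
\begin{enumerate}
\item If \textup{(GMM)} holds, then $R$ is finitely generated.
\item Suppose that $R_0$ has fraction field $K$ and that there is no lc
place over $R_0$. Then, without \textup{(GMM)}, $R$ is finitely generated
and $\Spec R$ has Gorenstein canonical singularities.
\end{enumerate}
\end{proposition}
\begin{proof}
\emph{Step 1. A log smooth model.} Let $W=\Spec R_0$. On any normal model
of $K$, only finitely many prime divisors lie outside $\cV$. Take a smooth
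model projective over $W$, and then a log resolution $Y$ of these
divisors. The prime divisors on $Y$ outside $\cV$ form a reduced snc
divisor $D+S$, where $D$ is the sum of the lc places on $Y$. We have
$$
 \dv_Y\Omega=Z-D,\qquad Z\ge0,\qquad \Supp Z\subset S .
$$
Therefore every divisor $v$ over $R_0$ satisfies
\begin{equation}\label{split}
 A_\Omega(v)=a(v,Y,D+S)+v(S)+v(Z),
\end{equation}
and the three terms on the right are nonnegative integers.

Each prime divisor on $Y\setminus S$ lies in $\cV$ or is an lc place over
$R_0$. Thus $R\subset\cO(Y\setminus S)$. A divisor whose centre is not
contained in $S$ is nonnegative on $\cO(Y\setminus S)$. By \eqref{split},
this applies to all lc places over $R_0$. Let $\cV_S$ be the set of
$v\in\cV$ with centre contained in $S$. Then
\begin{equation}\label{cut}
 R=\{f\in\cO(Y\setminus S)\mid v(f)\ge0\text{ for all }v\in\cV_S\}.
\end{equation}

\emph{Step 2. Finitely many conditions suffice.} Let $v\in\cV_S$. By
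\eqref{split}, we have $v(S)=1$ and $a(v,Y,D+S)=0$. So the centre of $v$
is a stratum of $D+S$ contained in exactly one component of $S$. At its
generic point $\eta$, let $s$ be an equation of that component and let
$z_1,\dots,z_l$ be equations of the components of $D$ through $\eta$. Then
$v$ is monomial in $(s,z)$, with weights $(1,k)$ for some
$k\in\Z_{>0}^l$.

Identify the completed local ring at $\eta$ with $\C(\eta)[[s,z]]$. A
function $f\in\cO(Y\setminus S)$ has an expansion $\sum c_{a,b}s^az^b$
with $a$ bounded below and $b\in\Z_{\ge0}^l$. Hence
$$
 v(f)=\min\{a+\langle k,b\rangle\mid c_{a,b}\ne0\}
$$
is nondecreasing in each entry of $k$. For a fixed stratum, we may
therefore keep in \eqref{cut} only those $v$ whose vector $k$ is minimal
in the coordinatewise order. By Dickson's lemma there are finitely many of
them. The number of strata is also finite. So \eqref{cut} remains true
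with $\cV_S$ replaced by a finite subset $\cV_0$.

\emph{Step 3. The log canonical ring.} Choose a model $Y'$ as in Step~1
which dominates $Y$ and on which every element of $\cV_0$ is a prime
divisor. Define $D'$, $S'$ and $Z'$ as before. By Step~1,
$R\subset\cO(Y'\setminus S')$. Conversely, let $f\in\cO(Y'\setminus S')$.
The prime divisors on $Y\setminus S$ and the elements of $\cV_0$ all
appear on $Y'$, and none is a component of $S'$. So
$f\in\cO(Y\setminus S)$ and $v(f)\ge0$ for $v\in\cV_0$. By Step~2,
$f\in R$. We have shown that $R=\cO(Y'\setminus S')$. Finally,
$$
 K_{Y'}+D'+\tfrac12S'\sim_\Q Z'+\tfrac12S' ,
$$
and the right side is effective with support exactly $S'$.
Lemma~\ref{lcring} proves (1).

\emph{Step 4. The case without lc places.} In (2), the morphism $Y'\to W$
is birational and $D'=0$. So Lemma~\ref{lcring} applies without (GMM). The
ring $R$ is normal with fraction field $K$. It is the intersection of the
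local rings of the prime divisors on $Y'\setminus S'$, and a nonzero
function is a unit in all but finitely many of them. By
\cite[Theorem~12.3]{Mat}, every prime divisor on $\Spec R$ is one of these
divisors. They all lie in $\cV$, so $\dv\Omega=0$ on $\Spec R$.

Thus the canonical divisor of $\Spec R$ is Cartier, and its log
discrepancies are given by $A_\Omega$. A divisor with a centre on
$\Spec R$ is over $R_0$, because $R_0\subset R$. It therefore has
$A_\Omega\ge1$, and $\Spec R$ is canonical. Canonical singularities are
rational \cite[Theorem~5.22]{KM}, hence Cohen--Macaulay, so $\Spec R$ is
Gorenstein.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{logcy}]
If $\cO(U)$ is finitely generated, take the $f_i$ to be generators.
Conversely, let $R_0=\C[f_1,\dots,f_k]$ and let $\cV$ be the set of prime
divisors on $U$. Since $\Omega$ has at most simple poles on an snc
compactification, $A_\Omega\ge0$ on all divisors. Every lc place over
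$R_0$ is nonnegative on $\cO(U)$ by hypothesis. So the ring $R$ of
Proposition~\ref{key} is $\cO(U)$.
\end{proof}

\section{Upper cluster algebras}

Let $\cU$ be an intersection of charts as in the introduction. For a
finite set $F\subset\cU$, let $C_F$ be the cone generated by the exponents
of the elements of $F$. It is a rational polyhedral cone.

\begin{lemma}\label{subcone}
Assume \textup{(GMM)}. The algebra $\cU_F$ of all elements of $\cU$ whose
exponents lie in $C_F$ is finitely generated.
\end{lemma}
\begin{proof}
We apply Proposition~\ref{key}(1) to $\Omega_x$ and $R_0=\C[F]$. Let $\cV$
consist of the prime divisors on the tori
$\Spec\C[y_1^{\pm1},\dots,y_m^{\pm1}]$ of all the charts. These divisors
are over $R_0$ and have $A_{\Omega_x}=1$. By \eqref{toric}, the lc places
over $R_0$ are the $v_w$ with $w$ in the dual cone of $C_F$. A Laurent
polynomial in $x$ is nonnegative at all of them exactly when its exponents
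lie in $C_F$. Hence $\cU_F=R\cap\cU$.

It remains to see that $R\subset\cU$. A prime divisor on the spectrum of a
chart either lies in $\cV$ or is a coordinate hyperplane. In the second
case it is an lc place, and it is over $R_0$ because the chart contains
$F$. So every element of $R$ lies in every chart.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
If a finite set $F$ generates $\cU$, then $C(\cU)=C_F$. Conversely,
suppose that finitely many vectors generate $C(\cU)$. Each is a
nonnegative combination of finitely many exponents, so $C(\cU)=C_F$ for
some finite $F\subset\cU$. Then $\cU=\cU_F$, and Lemma~\ref{subcone}
applies.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{rees}]
Let $P$ be the Newton polytope of $f\in\cU$. Adjoin a new variable $t$ and
its inverse to every chart. The intersection of the new charts is
$\cU[t^{\pm1}]$. For $F=\{ft\}$, the cone $C_F$ is the cone over
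$P\times\{1\}$. The algebra in Lemma~\ref{subcone} is then
$\bigoplus_{k\ge0}\cU_kt^k$.
\end{proof}

From now on $\cU$ is an upper cluster algebra of geometric type, and we do
not use (GMM).

\begin{lemma}\label{onto}
If $\pi(C(\cU))=\R^n$, then $\cU$ is finitely generated and $\Spec\cU$ has
Gorenstein canonical singularities.
\end{lemma}
\begin{proof}
Choose a finite set $F\subset\cU$ with $\pi(C_F)=\R^n$. Enlarge it to
contain $x_1,\dots,x_m$ and the inverses of the inverted frozen variables.
Put $R_0=\C[F]$ and $\Omega=\big(\prod_{j\in J}x_j\big)\Omega_x$. For a
divisor $v$ over $R_0$ we have
$$
 A_\Omega(v)=A_{\Omega_x}(v)+\sum_{j\in J}v(x_j)\ge0 .
$$
Suppose that equality holds. Then $v=v_w$ by \eqref{toric}, and $w_j=0$
for $j\in J$. The other frozen variables are units of $R_0$, so $w_j=0$
for every $j>n$. Thus $w$ factors through $\pi$. It is nonnegative on
$\pi(C_F)=\R^n$, so $w=0$, which is impossible. Hence there is no lc place
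of $\Omega$ over $R_0$.

The form $\Omega$ is regular and nowhere zero on the spectrum of each
cluster chart. Let $\cV$ be the set of prime divisors on these spectra.
Then $R=\cU$, and Proposition~\ref{key}(2) applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{red}]
A convex cone in $\R^n$ that lies in no closed half-space through the
origin is all of $\R^n$. So the theorem follows from \eqref{gvectors} and
Lemma~\ref{onto}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{finite}]
By \cite{Mil}, the quiver has a maximal green sequence unless it comes
from a closed surface with one puncture or is mutation equivalent to
$X_7$. By Theorem~\ref{red}, only these two cases remain. Let $w$ be a
linear functional that is nonnegative on $C(\cU)$, and view it as a weight
on the initial variables. These weights are nonnegative. By
Lemma~\ref{onto}, it suffices to prove that they vanish.

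\emph{Step 1. Closed surfaces with one puncture.} The clusters correspond
to ideal triangulations, there are no self-folded triangles, and the
exchange relations are the Ptolemy relations \cite{FST}. We use the
horocycle length
$$
 h=\sum_{\text{triangles }(a,b,c)}
 \Big(\frac a{bc}+\frac b{ca}+\frac c{ab}\Big),
$$
as in \cite{Lad}. Consider a quadrilateral with consecutive sides
$a,b,c,d$, cut by a diagonal $e$ into the triangles $(a,b,e)$ and
$(c,d,e)$. The other diagonal $e'$ satisfies $ee'=ac+bd$. Both before and
after the flip, the quadrilateral contributes
$$
 \frac e{ab}+\frac e{cd}+\frac{e'}{bc}+\frac{e'}{ad}
$$
to the sum. So $h$ is given by the same formula in every cluster, and
$h\in\cU$. Its coefficients are positive, so $w(a)\ge w(b)+w(c)$ for each
side $a$ of each triangle $(a,b,c)$. Adding the three inequalities of a
triangle gives $w(a)+w(b)+w(c)\le0$. Hence $w=0$.

\emph{Step 2. The quiver $X_7$.} Take the seed with variables $z,p_i,q_i$
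and arrows $z\to p_i\rightrightarrows q_i\to z$ for $i=1,2,3$. The
exchange relations are
$$
 p_ip_i'=z+q_i^2,\qquad q_iq_i'=z+p_i^2,\qquad
 zz'=p_1p_2p_3+q_1q_2q_3 .
$$
The mutation class contains just one other quiver, obtained by mutating at
$z$ \cite{DO}. The kernel of the first exchange matrix is spanned by
$(2,1,\dots,1)$. Mutation preserves rank, and the kernel of the second is
spanned by $(1,\dots,1)$. So in no seed are two columns proportional, and
all seeds are coprime \cite[Lemma~3.1]{BFZ}. By
\cite[Corollary~1.7]{BFZ}, a function lies in $\cU$ if it is Laurent in
our cluster and in the seven adjacent ones. Put
$$
 G_i=\frac{p_i^2+q_i^2+z}{p_iq_i},\qquad
 h=\frac{G_1^2+G_2^2+G_3^2+G_1G_2G_3-4}{z}.
$$
Since $G_i=(p_i+p_i')/q_i=(q_i+q_i')/p_i$, the function $h$ stays Laurent
after mutation at any $p_i$ or $q_i$. At $z=0$ we have $G_i=u_i+u_i^{-1}$
with $u_i=p_i/q_i$. The numerator of $h$ then vanishes when
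$u_1u_2u_3=-1$. So its value at $z=0$ is divisible by
$p_1p_2p_3+q_1q_2q_3$ in the Laurent ring, and $h$ stays Laurent after
mutation at $z$. Thus $h\in\cU$.

Each $G_i^2$ has constant term $2$, and $G_1G_2G_3$ has none. So $z^{-1}$
occurs in $h$ with coefficient $2$, which forces $w(z)=0$. The monomials
$z/p_i$ and $z/q_i$ occur in $p_i'$ and $q_i'$, so $w(p_i)=w(q_i)=0$ as
well.
\end{proof}

\end{document}
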